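\documentclass[letterpaper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\LA}{\ensuremath{\mathrm{LA}}}

\begin{document}

\title{A Constant-Competitive Algorithm for\\ Online Machine Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A system that promises to meet deadlines must provide its computing capacity before it knows the future workload. We study online machine minimization, a problem posed by Phillips, Stein, Torng and Wein~\cite{Phillips} in 1997. Jobs with hard deadlines arrive over time and must be scheduled preemptively on as few identical machines as possible. The best previous competitive ratio is $\mathcal{O}(\log\log m)$, where $m$ is the optimal number of machines. It has been open whether a constant ratio is possible.

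We answer this question affirmatively. We give a deterministic polynomial-time online algorithm that uses at most $9m$ machines if $m$ is known, and fewer than $36m$ machines otherwise. It builds on an idea from the right-sizing of data centers~\cite{AQ}: solve the workload truncated at the current time for every number of machines, and base a lazy decision on the slopes of the resulting convex function. As a consequence, we also obtain a constant-competitive algorithm for minimum-energy deadline scheduling on parallel machines with wake-up costs.
\end{abstract}

\section{Introduction}

Real-time systems and data centers process jobs that have to be finished by given deadlines. If all jobs are known in advance, a flow computation determines how many machines are needed. In practice, jobs become known only when they arrive. A scheduler may then delay the wrong job, and it has to make up for such mistakes with additional machines. We investigate how many additional machines are necessary.

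\medskip
\noindent{\bf Problem Formulation.}
An instance consists of jobs $1,\dots,n$. Job $j$ has a release time $r_j\ge 0$, a deadline $d_j$ and a processing time $p_j$ with $0<p_j\le d_j-r_j$. Its \emph{window} is $I_j\coloneqq[r_j,d_j)$ and its \emph{laxity} is $\ell_j\coloneqq d_j-r_j-p_j$. Jobs are numbered in order of arrival, so $r_1\le\dots\le r_n$. A schedule on identical unit-speed machines is \emph{feasible} if each job $j$ is processed for $p_j$ time units within $I_j$. At any time, a machine processes at most one job and a job uses at most one machine. A job may be interrupted and resumed on any machine at no cost.

Let $m$ be the smallest number of machines that admits a feasible schedule. An online algorithm learns job $j$, including $p_j$ and $d_j$, at time $r_j$. It is \emph{$c$-competitive} if it schedules every instance feasibly on at most $cm$ machines. The question is whether this is possible with a constant~$c$.

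\medskip
\noindent{\bf Previous Work.}
Horn~\cite{Horn} reduced the offline problem to maximum flow. Phillips et al.~\cite{Phillips} showed that Least Laxity First is $\mathcal{O}(\log(p_{\max}/p_{\min}))$-competitive, and they proved a lower bound of $5/4$ for all deterministic online algorithms. They also showed that Earliest Deadline First (EDF) needs no additional machines if its machines are twice as fast as those of the optimum.

For unit speed, the first ratio depending only on $m$ was found by Chen, Megow and Schewior~\cite{CMS}. Their algorithm is $\mathcal{O}(\log m)$-competitive in general, and $\mathcal{O}(1)$-competitive if the windows are laminar or agreeable. Azar and Cohen~\cite{AzarCohen} improved the general bound to $\mathcal{O}(\log m/\log\log m)$. Im, Moseley, Pruhs and Stein~\cite{IMPS} obtained $\mathcal{O}(\log\log m)$, which to our knowledge is the best bound so far. For unit processing times, the optimal ratio is $e$; see Devanur et al.~\cite{Devanur}.

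A recent preprint~\cite{Energy} relates machine minimization to online energy minimization on parallel machines with wake-up costs. It achieves a ratio of $\mathcal{O}(1+\log\log(2+m))$ for the energy problem and shows that a constant ratio there would also settle the question above.

Our approach comes from a different problem. In data-center right-sizing, one chooses the number of active servers over time so as to minimize convex operating costs plus a cost $\beta$ per power-up. Lin et al.~\cite{Lin} introduced the algorithm Lazy Capacity Provisioning for this problem, and Albers and Quedenfeld~\cite{AQ} analyzed it for integral numbers of servers. They consider the optimal cost of the workload truncated at the current time as a function of the number of servers. This function is convex, and the algorithm's upper bound $x^U$ is the point where its slope crosses $\beta$ \cite[Lemmas~8 and~9]{AQ}. Their model has neither individual jobs nor deadlines.

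\medskip
\noindent{\bf Our Contribution.}
We show that online machine minimization admits a constant competitive ratio on general instances.

In Section~\ref{sec:lazy} we transfer the idea of~\cite{AQ} to deadline scheduling. For each job, we take the jobs that arrived after it, truncate them at the current time, and determine how much of their work does not fit on $x$ machines. This \emph{overflow} is convex in $x$. A fixed share of the job's laxity takes the role of $\beta$ and defines a bound $x^U$. The job waits whenever the overflow on $x^U$ machines is growing quickly. Convexity limits the total waiting time of a job, and an exchange argument limits the number of jobs that do not wait.

Like the algorithm of Chen et al.~\cite{CMS}, ours scans the jobs from the latest to the earliest and maintains a counter. Their counter is the number of running jobs, and a waiting job is charged to one of many small budgets into which its laxity is divided. Our counter is derived from the overflow. This is what allows us to lose only a factor of~2 in the laxity.

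In Section~\ref{sec:main} we remove this factor and prove the main result: $9m$ machines suffice if $m$ is known, and the competitive ratio is at most $36$ in general. This section uses known ideas. The separation of loose and tight jobs, the analysis of EDF for loose jobs and the doubling of $m$ follow~\cite{CMS}. Bounds on the effect of reducing laxities appear in~\cite{CMSmigration,IMPS}. We prove all the statements that we need.

Finally, in Section~\ref{sec:energy} we derive a constant competitive ratio for energy minimization with wake-up costs. The connection between the two problems is due to~\cite{Energy}. We include a direct reduction to keep the paper self-contained.

\section{Lazy activation}
\label{sec:lazy}

Let $[k]\coloneqq\{1,\dots,k\}$ and $(z)^+\coloneqq\max\{z,0\}$. A \emph{time set} is a finite union of bounded intervals of $\mathbb{R}$. The total length of a time set $T$ is denoted by $|T|$.

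In this section we ignore the processing times. Instead, each job $j$ arrives with an \emph{allowance} $a_j\ge 0$, and we are given an integer $k\ge 1$ such that
\begin{equation}\label{eq:density}
\sum_{j=1}^n \big(|T\cap I_j|-a_j\big)^+\le k\,|T| \qquad\text{for every time set } T.
\end{equation}
At each time, we have to select a small set of \emph{active} jobs. Each job should be active during all of its window, except for a total time comparable to its allowance.

\subsection{Algorithm}
\label{sec:lazy:alg}

For a set $J$ of jobs, a time set $T$ and an integer $x\ge 0$, let
\[
g(J,T,x)\coloneqq\sum_{i\in J}\big(|T\cap I_i|-a_i\big)-x\,|T| .
\]
For $j\in[n+1]$ and $t\ge0$, define the \emph{overflow}
\begin{equation}\label{eq:W}
W_j(t,x)\coloneqq\max\big\{g(J,T,x)\;\big|\; J\subseteq\{j,\dots,n\},\ T\subseteq[0,t)\big\}.
\end{equation}
It has the following meaning (see the proof of Lemma~\ref{lem:time}). Cut off the windows of jobs $j,\dots,n$ at time $t$, and require each job $i$ to run for all but $a_i$ time units of its truncated window. Then $W_j(t,x)$ is the amount of this work that $x$ machines cannot process.

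Let $N_J(s)$ be the number of jobs in $J$ whose window contains $s$. For fixed $J$, the set $T=\{s\in[0,t)\mid N_J(s)>x\}$ maximizes $g(J,T,x)$. Hence the maximum in~\eqref{eq:W} is attained, and
\begin{equation}\label{eq:Wint}
W_j(t,x)=\max_{J\subseteq\{j,\dots,n\}}\left\{\int_0^t\big(N_J(s)-x\big)^+\,ds-\sum_{i\in J}a_i\right\}.
\end{equation}
In particular, $W_j(\cdot,x)$ is continuous and piecewise linear with finitely many pieces. Its right derivative at $t$ is called the \emph{overflow rate} and is denoted by $w_j(t,x)$. Condition~\eqref{eq:density} gives $g(J,T,k)\le0$, with equality for $J=T=\emptyset$. Therefore,
\begin{equation}\label{eq:zero}
W_j(t,k)=0\quad\text{and}\quad w_j(t,k)=0\qquad\text{for all $j$ and $t$.}
\end{equation}

The algorithm has an integer parameter $h\ge1$ and compares two quantities. The first one is the \emph{level}
\[
c_j(t)\coloneqq\min\{x\in\{0,\dots,k\}\mid w_j(t,x)<h\},
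\]
which is well defined by~\eqref{eq:zero}. For the second one, let
\[
\Delta_j(t,x)\coloneqq W_{j+1}(t,x-1)-W_{j+1}(t,x)\qquad\text{for } j\in[n],\ x\in[k].
\]
This is the amount by which the $x$-th machine reduces the overflow of the jobs that arrived after $j$. The \emph{upper bound} $x^U_j(t)$ is the largest $x\in[k]$ with $\Delta_j(t,x)\ge a_j$. If there is no such $x$, then $x^U_j(t)\coloneqq0$.

Job $j$ is \emph{ripe} at time $t$ if $r_j+a_j\le t<d_j$. The algorithm \emph{Lazy Activation}, $\LA(k,h)$, consists of one rule:
\begin{equation}\label{eq:rule}
\text{job $j$ is active at time $t$}\quad\Longleftrightarrow\quad\text{$j$ is ripe at time $t$ and } c_{j+1}(t)\le x^U_j(t).
\end{equation}

This rule can be applied online. For $t'\le r_i$, job $i$ does not affect the integral over $[0,t')$ in~\eqref{eq:Wint}, so it can be omitted from the maximum. Thus, up to the first release time after $t$, the functions $W_j(\cdot,x)$ depend only on the jobs released by time $t$. The same is then true of their values and right derivatives at $t$.

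\subsection{Properties of the overflow}

We begin by showing that the overflow grows at least as fast if we add jobs or remove machines. The proof is an exchange of unions and intersections, as in Topkis~\cite{Topkis}. It makes no assumption on how the windows overlap.

\begin{lemma}\label{lem:exchange}
Let $1\le i\le j\le n+1$, $0\le y\le x$ and $0\le s\le t$. Then
\[
W_j(t,x)-W_j(s,x)\le W_i(t,y)-W_i(s,y).
\]
In particular, $w_j(s,x)\le w_i(s,y)$ and $c_j(s)\le c_i(s)$.
\end{lemma}

\begin{proof}
Let $(A,S)$ attain the maximum in $W_i(s,y)$, and let $(B,T)$ attain the maximum in $W_j(t,x)$. The pair $(A\cap B,S\cap T)$ is admissible for $W_j(s,x)$, and the pair $(A\cup B,S\cup T)$ is admissible for $W_i(t,y)$. It is therefore enough to show that
\begin{equation}\label{eq:exchange}
g(A,S,y)+g(B,T,x)\le g(A\cap B,S\cap T,x)+g(A\cup B,S\cup T,y).
\end{equation}
We compare the three kinds of terms in $g$.

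Each allowance occurs equally often on both sides.

A job $q\in A\cap B$ contributes the length $|S\cap I_q|+|T\cap I_q|$ to both sides. A job $q$ in exactly one of the sets $A$ and $B$ contributes $|S\cap I_q|$ or $|T\cap I_q|$ to the left side. It contributes $|(S\cup T)\cap I_q|$ to the right side, which is at least as much.

Finally, the machine terms subtracted on the left are at least those subtracted on the right, because
\[
y|S|+x|T|-x|S\cap T|-y|S\cup T|=(x-y)\,|T\setminus S|\ge0 .
\]
This proves~\eqref{eq:exchange}. Dividing the inequality of the lemma by $t-s$ and letting $t\downarrow s$ gives $w_j(s,x)\le w_i(s,y)$. The case $y=x$ yields $c_j(s)\le c_i(s)$.
\end{proof}

The next lemma is the counterpart of the convexity and slope lemmas of~\cite{AQ}.

\begin{lemma}\label{lem:slope}
The value $\Delta_j(t,x)$ is non-negative, non-increasing in $x$ and non-decreasing in $t$. In particular, for $x\in[k]$ we have $\Delta_j(t,x)\ge a_j$ if and only if $x\le x^U_j(t)$.
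\end{lemma}

\begin{proof}
By~\eqref{eq:Wint}, $W_{j+1}(t,\cdot)$ is a maximum of non-increasing convex functions, so it is non-increasing and convex. This gives the first two properties and the last statement. For $s\le t$, Lemma~\ref{lem:exchange} yields
\[
W_{j+1}(t,x)-W_{j+1}(s,x)\le W_{j+1}(t,x-1)-W_{j+1}(s,x-1),
\]
which is equivalent to $\Delta_j(s,x)\le\Delta_j(t,x)$.
\end{proof}

Until its deadline, the truncated window of job $j$ contains the truncated windows of all later jobs. This leads to a simple recursion.

\begin{lemma}\label{lem:recursion}
For $t\in[r_j,d_j]$ and $x\in[k]$,
\[
W_j(t,x)=\max\big\{W_{j+1}(t,x),\;W_{j+1}(t,x-1)-a_j\big\}.
\]
\end{lemma}

\begin{proof}
In~\eqref{eq:Wint}, the sets that do not contain $j$ give the first term. Every other set has the form $J\cup\{j\}$ with $J\subseteq\{j+1,\dots,n\}$. For all $s\in[0,t)$ we have
\[
\big(N_{J\cup\{j\}}(s)-x\big)^+=\big(N_J(s)-(x-1)\big)^+ .
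\]
Indeed, if $s\ge r_j$, then $s\in I_j$. If $s<r_j$, then no job of $J\cup\{j\}$ has been released, and both sides are zero because $x\ge1$. Hence the sets containing $j$ give the second term.
\end{proof}

It remains to describe the case $x=0$.

\begin{lemma}\label{lem:ripe}
The rate $w_j(t,0)$ equals the number of jobs $i\ge j$ that are ripe at time $t$.
\end{lemma}

\begin{proof}
For $x=0$, the set $T=[0,t)$ is optimal in~\eqref{eq:W}. Thus, $W_j(t,0)=\sum_{i\ge j}(|[0,t)\cap I_i|-a_i)^+$. The right derivative of the $i$-th summand is $1$ if $r_i+a_i\le t<d_i$, and $0$ otherwise.
\end{proof}

\subsection{Analysis}

First, we bound the number of active jobs. Apart from the $h$ most recent ripe jobs, every active job raises the level.

\begin{lemma}\label{lem:count}
At any time, at most $k+h-1$ jobs are active.
\end{lemma}

\begin{proof}
Fix a time $t$. We distinguish two kinds of active jobs $j$.

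\textbf{Case 1:} $c_{j+1}(t)=0$. Then $w_{j+1}(t,0)<h$. By Lemma~\ref{lem:ripe}, fewer than $h$ ripe jobs have an index greater than $j$. Since $j$ is ripe itself, there are at most $h$ active jobs of this kind.

\textbf{Case 2:} $c\coloneqq c_{j+1}(t)\ge1$. By~\eqref{eq:rule}, we have $c\le x^U_j(t)$. Lemma~\ref{lem:slope} implies that $\Delta_j(t',c)\ge a_j$ for all $t'\ge t$. Hence the second term in Lemma~\ref{lem:recursion} attains the maximum, that is,
\[
W_j(t',c)=W_{j+1}(t',c-1)-a_j\qquad\text{for all } t'\in[t,d_j].
\]
Since $t<d_j$, we may take right derivatives at $t$. We obtain
\[
w_j(t,c)=w_{j+1}(t,c-1)\ge h,
\]
where the inequality follows from the definition of $c=c_{j+1}(t)$. By Lemma~\ref{lem:exchange}, $w_j(t,x)\ge h$ holds for all $x\le c$. Therefore,
\[
c_{j+1}(t)<c_j(t)\le k .
\]
If $i<j$ is another active job of this kind, then Lemma~\ref{lem:exchange} gives $c_{i+1}(t)\ge c_j(t)>c_{j+1}(t)$. So the jobs of Case~2 have pairwise different values $c_{j+1}(t)\in\{1,\dots,k-1\}$, and there are at most $k-1$ of them.
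\end{proof}

Next, we bound the waiting time. Whenever a ripe job is inactive, the slopes that are still below its allowance grow at a total rate of at least $h$.

\begin{lemma}\label{lem:wait}
Within its window, job $j$ is inactive for at most $(1+k/h)\,a_j$ time units.
\end{lemma}

\begin{proof}
Within $I_j$, the job fails to be ripe for at most $a_j$ time units. To bound the remaining inactive time, consider
\[
\Phi(t)\coloneqq\sum_{x=1}^k\min\{\Delta_j(t,x),\,a_j\}.
\]
This function is continuous and piecewise linear. By Lemma~\ref{lem:slope}, each summand is non-decreasing in $t$, and $0\le\Phi(t)\le k a_j$.

Suppose that $j$ is ripe but inactive at time $t$, and let $c\coloneqq c_{j+1}(t)$. By~\eqref{eq:rule}, $c>x^U_j(t)\ge0$. Lemma~\ref{lem:slope} shows that $\Delta_j(t,x)<a_j$ for all $x\in\{c,\dots,k\}$. For these $x$, the summand equals $\Delta_j(\cdot,x)$ in a neighborhood of $t$. Thus, the right derivative of $\Phi$ at $t$ is at least
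\[
\sum_{x=c}^k\big(w_{j+1}(t,x-1)-w_{j+1}(t,x)\big)
=w_{j+1}(t,c-1)-w_{j+1}(t,k)\ge h .
\]
The inequality uses the definition of $c$ and equation~\eqref{eq:zero}. As $\Phi$ never decreases and increases by at most $ka_j$ in total, job $j$ is ripe and inactive for at most $ka_j/h$ time units.
\end{proof}

For the running time, we assume that all input numbers are rational.

\begin{lemma}\label{lem:time}
The set of active jobs changes only polynomially often and can be computed in time polynomial in $k$ and the input length.
\end{lemma}

\begin{proof}
We first evaluate $W_j(t,x)$ for given $j$, $t$ and $x$, using Horn's network~\cite{Horn}. Let $p'_i\coloneqq|I_i\cap[0,t)|-a_i$ for $i\ge j$. Jobs with $p'_i\le0$ cannot increase $g$ and are discarded. The release times and deadlines divide $[0,t)$ into at most $2n+1$ intervals $Q$. Create an arc of capacity $p'_i$ from the source to job $i$, an arc of capacity $|Q|$ from $i$ to each $Q\subseteq I_i$, and an arc of capacity $x|Q|$ from $Q$ to the sink.

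Consider a cut whose source side contains the job set $J$ and intervals with union $T$. Its capacity is
\[
\sum_{i\notin J}p'_i+\sum_{i\in J}\big|(I_i\cap[0,t))\setminus T\big|+x|T|=\sum_i p'_i-g(J,T,x).
\]
The optimal set $T$ described before~\eqref{eq:Wint} is a union of intervals $Q$. Hence a minimum cut yields $W_j(t,x)$ together with a maximizing set $J$.

Between two consecutive release times or deadlines, each expression in~\eqref{eq:Wint} is affine in $t$ with a slope in $\{0,\dots,n\}$. On such an interval, $W_j(\cdot,x)$ is therefore convex with at most $n+1$ pieces, and each evaluation returns a supporting line. All pieces can be found by the method of Eisner and Severance~\cite{ES}. Evaluate the function at both endpoints, and then at the intersection of the two lines if they differ. If the value there lies above these lines, recurse on both sides. Each such branching finds a new integral slope, so $\mathcal{O}(n)$ evaluations suffice. All evaluation points are input times or intersections of two lines from~\eqref{eq:Wint}, so they have polynomial encoding length.

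The decision~\eqref{eq:rule} can change only at a time $r_j$, $r_j+a_j$ or $d_j$, at a breakpoint of some $W_j(\cdot,x)$, or when some $\Delta_j(\cdot,x)$ reaches $a_j$. By Lemma~\ref{lem:slope}, the last event occurs at most once for each pair $(j,x)$. Whenever a job arrives, the algorithm computes all these times for the jobs known so far and follows the resulting plan until the next arrival.
\end{proof}

Lemmas~\ref{lem:count}, \ref{lem:wait} and~\ref{lem:time} together give the result of this section.

\begin{theorem}\label{thm:lazy}
If condition~\eqref{eq:density} holds, then the online algorithm $\LA(k,h)$ has at most $k+h-1$ active jobs at any time, and each job $j$ is active for at least $|I_j|-(1+k/h)a_j$ time units within its window. The running time is polynomial in $k$ and the input length.
\end{theorem}

\section{Online machine minimization}
\label{sec:main}

We now return to the scheduling problem. At first, we assume that we know an integer $m\ge1$ such that the instance is feasible on $m$ machines. It does not have to be the smallest such number. The assumption is removed in Section~\ref{sec:main:ratio}.

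\subsection{Algorithm}

Job $j$ is \emph{loose} if $p_j\le|I_j|/2$, and \emph{tight} otherwise. Algorithm $\mathcal{A}_m$ schedules the two classes on separate machines.
\begin{itemize}
\item The tight jobs are passed to $\LA(k,k)$ with $k\coloneqq\lceil 5m/2\rceil$ and allowances $a_j\coloneqq\ell_j/2$. A tight job is processed whenever it is active and unfinished. Finished jobs remain part of the input of $\LA$.
\item The loose jobs are scheduled by EDF on $4m$ machines. At any time, EDF processes the $4m$ released and unfinished jobs with the earliest deadlines, or all of them if there are fewer. Ties are broken by index.
\end{itemize}

\subsection{Tight jobs}

To apply Theorem~\ref{thm:lazy}, we have to verify condition~\eqref{eq:density}. We start from the standard load bound; see~\cite{CMS}.

\begin{lemma}\label{lem:load}
Every time set $T$ satisfies $\sum_j(|T\cap I_j|-\ell_j)^+\le m|T|$.
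\end{lemma}

\begin{proof}
Consider a feasible schedule on $m$ machines. Job $j$ is processed during all but $\ell_j$ time units of $I_j$, so it is processed for at least $(|T\cap I_j|-\ell_j)^+$ time units during $T$. The machines can do at most $m|T|$ units of work during $T$.
\end{proof}

To replace $\ell_j$ by $\ell_j/2$, we enlarge $T$. The construction is a variant of Riesz's rising sun lemma.

\begin{lemma}\label{lem:expand}
For every time set $T$ there is a time set $T'$ with $|T'|\le3|T|$ such that each bounded interval $I$ satisfies $I\subseteq T'$ or $|T'\cap I|\ge2|T\cap I|$.
\end{lemma}

\begin{proof}
Consider an initially empty reservoir that is filled at rate $2$ during $T$. It is drained at rate $1$ whenever it is non-empty or being filled. Let $T^+$ be the set of times at which it is drained. Then $T^+$ is a time set with $T\subseteq T^+$ and $|T^+|=2|T|$. Define $T^-$ in the same way with time running backwards, and let $T'\coloneqq T^+\cup T^-$. Both sets contain $T$, so $|T'|\le3|T|$.

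Let $I$ have endpoints $u\le v$, and suppose that there is a point $z\in I\setminus T'$. The forward reservoir is empty at time $z$. Everything that entered it during $[u,z]$ has thus left during $[u,z]$, which gives $|T^+\cap[u,z]|\ge2|T\cap[u,z]|$. Symmetrically, $|T^-\cap[z,v]|\ge2|T\cap[z,v]|$. Adding the two inequalities proves the claim.
\end{proof}

\begin{lemma}\label{lem:tight}
Every time set $T$ satisfies $\sum_{j\text{ tight}}(|T\cap I_j|-\ell_j/2)^+\le\frac52m|T|$.
\end{lemma}

\begin{proof}
Let $T'$ be the set given by Lemma~\ref{lem:expand}. For a tight job $j$, write $u_j\coloneqq|T\cap I_j|$ and $u'_j\coloneqq|T'\cap I_j|$. We claim that
\begin{equation}\label{eq:halve}
(2u_j-\ell_j)^+\le(u'_j-\ell_j)^++2(u_j-\ell_j)^+ .
\end{equation}
This is clear if $u'_j\ge2u_j$. Otherwise $I_j\subseteq T'$, and so $u'_j=|I_j|\ge2\ell_j$ because $j$ is tight. The right side of~\eqref{eq:halve} is then at least $\ell_j+2(u_j-\ell_j)=2u_j-\ell_j$. It is also non-negative, so the claim holds.

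We sum~\eqref{eq:halve} over the tight jobs and apply Lemma~\ref{lem:load} to both $T'$ and $T$. This gives
\[
2\sum_{j\text{ tight}}(u_j-\ell_j/2)^+\le m|T'|+2m|T|\le5m|T|.\qedhere
\]
\end{proof}

\subsection{Loose jobs}

The following lemma is a special case of a result of Chen et al.~\cite{CMS}.

\begin{lemma}\label{lem:loose}
EDF on $4m$ machines finishes every loose job by its deadline.
\end{lemma}

\begin{proof}
For the analysis, let EDF keep processing jobs that are late. Suppose that job $j$ is unfinished at time $d\coloneqq d_j$. We delete all jobs of lower priority than $j$, which does not change the processing of the others. All remaining deadlines are at most $d$.

Let $R(t)$ be the total unfinished work at time $t$, including that of unreleased jobs, and let $G(t)\coloneqq R(t)-2m(d-t)$. Feasibility on $m$ machines gives $R(0)\le md$, so $G(0)\le0<G(d)$. Let $t$ be the earliest point at which the continuous function $G$ attains its maximum on $[0,d]$. Then $t>0$ and $G(t)>0$. For $s\in[0,t)$ we have $G(s)<G(t)$, that is,
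\begin{equation}\label{eq:edf}
R(s)-R(t)<2m(t-s).
\end{equation}

Let $U$ be the set of jobs that are released before $t$ and unfinished at $t$. Immediately before $t$, at least $\min\{|U|,4m\}$ machines are busy. By~\eqref{eq:edf}, this implies $|U|<2m$.

A job $i\in U$ waits only if all $4m$ machines are busy. By~\eqref{eq:edf} with $s=r_i$, this happens during less than half of $[r_i,t)$. Hence the unfinished work of $i$ at time $t$ is at most
\[
p_i-\frac{t-r_i}{2}\le\frac{d-r_i}{2}-\frac{t-r_i}{2}=\frac{d-t}{2}.
\]
The jobs released at or after $t$ have their windows in $[t,d)$, so their total work is at most $m(d-t)$. Altogether, $R(t)\le|U|(d-t)/2+m(d-t)\le2m(d-t)$. This contradicts $G(t)>0$.
\end{proof}

\subsection{Competitive ratio}
\label{sec:main:ratio}

We can now combine the two classes.

\begin{theorem}\label{thm:known}
If the instance is feasible on $m$ machines, then the deterministic online algorithm $\mathcal{A}_m$ computes a feasible schedule on at most $9m$ machines.
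\end{theorem}

\begin{proof}
By Lemma~\ref{lem:tight}, the tight jobs satisfy condition~\eqref{eq:density} with $a_j=\ell_j/2$ and $k=\lceil5m/2\rceil$. We apply Theorem~\ref{thm:lazy} with $h=k$. At most $2k-1\le5m$ tight jobs are active at any time, so each of them can have its own machine. A tight job $j$ is active for at least $|I_j|-2a_j=p_j$ time units within its window, so it meets its deadline. By Lemma~\ref{lem:loose}, the loose jobs meet their deadlines on $4m$ further machines.
\end{proof}

If the optimum is unknown, we estimate it by doubling.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time online algorithm for machine minimization that is $36$-competitive.
\end{theorem}

\begin{proof}
When job $j$ arrives, we compute the optimal number $m_j$ of machines for jobs $1,\dots,j$ by maximum flow~\cite{Horn}. We assign $j$ to group $i=\lceil\log_2m_j\rceil$. Group $i$ is scheduled by $\mathcal{A}_{2^i}$ on its own $9\cdot2^i$ machines, which are opened when its first job arrives.

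If $j$ is the last job of group $i$, then the group is a subset of $\{1,\dots,j\}$ and $m_j\le2^i$. The group is thus feasible on $2^i$ machines, and by Theorem~\ref{thm:known} all its deadlines are met.

Let $m=m_n$ be the optimum for the whole instance. The largest group index is $i^\ast=\lceil\log_2m\rceil$, and $2^{i^\ast}<2m$. The total number of machines is at most
\[
\sum_{i=0}^{i^\ast}9\cdot2^i<18\cdot2^{i^\ast}<36m .
\]
Since $m_j\le j$, each parameter $k$ is at most linear in the number of released jobs. By Theorem~\ref{thm:lazy}, the running time is polynomial.
\end{proof}

\section{Energy minimization with wake-up costs}
\label{sec:energy}

In this section, an unlimited number of machines is available, and all of them are initially asleep. A machine can process jobs only while it is awake. It then consumes one unit of energy per time unit, and each wake-up costs $\beta>0$. The goal is a feasible schedule of minimum total energy. By scaling time, we may assume that $\beta=1$.

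\subsection{Algorithm}
\label{sec:energy:alg}

We divide the jobs into three classes that use separate machines.
\begin{itemize}
\item A job with $p_j\ge1/2$ is \emph{long}. It is processed at once on its own machine, which then returns to sleep.
\item A job with $p_j<1/2$ and $|I_j|\le2$ is \emph{urgent}. For each integer $b$, the urgent jobs released in $[b,b+1)$ are scheduled by a separate copy of the algorithm of Theorem~\ref{thm:main}. Each machine that this copy opens stays awake until time $b+3$.
\item All other jobs are \emph{flexible}. At each integral time $b$, we check whether some released and unprocessed flexible job has a deadline smaller than $b+2$. If so, we \emph{flush}: all released and unprocessed flexible jobs are processed during $[b,b+1)$. They are packed one after another, and a new machine is woken whenever the next job does not fit. These machines return to sleep at time $b+1$.
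\end{itemize}
A flexible job satisfies $\lfloor d_j\rfloor-1>d_j-2>r_j$. Hence it is flushed no later than at time $\lfloor d_j\rfloor-1$ and meets its deadline. The schedules for the other two classes are feasible as well.

\subsection{Analysis}

\begin{theorem}
The algorithm of Section~\ref{sec:energy:alg} is $\mathcal{O}(1)$-competitive for energy.
\end{theorem}

\begin{proof}
Consider any feasible schedule. Let $\mathcal{Q}$ be the multiset of maximal intervals during which one of its machines is awake. Its energy is $C=\sum_{Q\in\mathcal{Q}}(|Q|+1)$, and $\sum_jp_j\le C$.

A long job costs $p_j+1\le3p_j$.

Let $\mu_b$ be the optimal number of machines for the urgent jobs released in $[b,b+1)$. Their windows lie in $[b,b+3)$, so at least $\mu_b$ members of $\mathcal{Q}$ meet this interval. A member $Q$ meets at most $|Q|+4$ of the intervals $[b,b+3)$. Thus, $\sum_b\mu_b\le4C$. By Theorem~\ref{thm:main}, the algorithm opens at most $36\mu_b$ machines for these jobs, each at a cost of at most~$4$. The urgent jobs therefore cost at most $576C$.

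In a flush with total work $P$, every machine except the last one receives more than $1/2$ units of work. So the flush costs at most $2(2P+1)$. Let $b_1<\dots<b_F$ be the flush times, and let $b_0\coloneqq-\infty$. The $i$-th flush is triggered by a job whose window lies in $(b_{i-1},b_i+2)$. Since $b_{i+3}\ge b_i+3$, the windows for $i=1,5,9,\dots$ have pairwise distance at least~$1$. Each of them is met by a member of $\mathcal{Q}$, and a member $Q$ meets at most $|Q|+1$ of them. Hence $F\le4C$.

In total, the energy of the algorithm is at most $4\sum_jp_j+2F+576C\le588C$.
\end{proof}

\section{Summary}

We showed that preemptive online machine minimization has a constant competitive ratio, improving on the previous bound of $\mathcal{O}(\log\log m)$. Our deterministic polynomial-time algorithm needs at most $9m$ machines if the optimum $m$ is known, and fewer than $36m$ otherwise. It lets a job wait according to the slopes of a convex function that describes the truncated workload of the later jobs. The result also gives a constant competitive ratio for energy minimization with wake-up costs. We have not determined the best constants. For known $m$, the optimal deterministic ratio lies between $5/4$~\cite{Phillips} and~$9$.

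\appendix

\section{Variables and notation}

\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|p{12cm}|}
\hline
\textbf{Variable} & \textbf{Description}\\
\hline
$a_j$ & Allowance of job $j$. In Section~\ref{sec:main}, $a_j=\ell_j/2$.\\
$\mathcal{A}_m$ & Online algorithm for instances that are feasible on $m$ machines.\\
$c_j(t)$ & Level, i.e., the smallest $x$ with $w_j(t,x)<h$.\\
$\Delta_j(t,x)$ & The difference $W_{j+1}(t,x-1)-W_{j+1}(t,x)$.\\
$h$ & Threshold for the overflow rate.\\
$I_j$, $\ell_j$ & Window $[r_j,d_j)$ and laxity $|I_j|-p_j$ of job $j$.\\
$k$ & Load bound in condition~\eqref{eq:density}.\\
$m$ & Optimal number of machines, or a known upper bound on it.\\
$N_J(s)$ & Number of jobs in $J$ whose window contains $s$.\\
$r_j$, $d_j$, $p_j$ & Release time, deadline and processing time of job $j$.\\
$W_j(t,x)$ & Overflow of jobs $j,\dots,n$ on $x$ machines up to time $t$, see~\eqref{eq:W}.\\
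$w_j(t,x)$ & Right derivative of $W_j(t,x)$ with respect to $t$.\\
$x^U_j(t)$ & Largest $x\in[k]$ with $\Delta_j(t,x)\ge a_j$, or $0$ if there is none.\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{12}

\bibitem{AQ}
Susanne Albers and Jens Quedenfeld.
\newblock Optimal algorithms for right-sizing data centers --- extended version.
\newblock arXiv:1807.05112, 2018.

\bibitem{AzarCohen}
Yossi Azar and Sarel Cohen.
\newblock An improved algorithm for online machine minimization.
\newblock {\em Operations Research Letters}, 46(1):128--133, 2018.

\bibitem{CMSmigration}
Lin Chen, Nicole Megow, and Kevin Schewior.
\newblock The power of migration in online machine minimization.
\newblock In {\em Proc. 28th ACM Symposium on Parallelism in Algorithms and Architectures (SPAA'16)}, 2016.

\bibitem{CMS}
Lin Chen, Nicole Megow, and Kevin Schewior.
\newblock An $\mathcal{O}(\log m)$-competitive algorithm for online machine minimization.
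\newblock {\em SIAM Journal on Computing}, 47(6):2057--2077, 2018.

\bibitem{Devanur}
Nikhil Devanur, Konstantin Makarychev, Debmalya Panigrahi, and Grigory Yaroslavtsev.
\newblock Online algorithms for machine minimization.
\newblock arXiv:1403.0486, 2014.

\bibitem{ES}
Mark~J. Eisner and Dennis~G. Severance.
\newblock Mathematical techniques for efficient record segmentation in large shared databases.
\newblock {\em Journal of the ACM}, 23(4):619--635, 1976.

\bibitem{Horn}
W.~A. Horn.
\newblock Some simple scheduling algorithms.
\newblock {\em Naval Research Logistics Quarterly}, 21(1):177--185, 1974.

\bibitem{IMPS}
Sungjin Im, Benjamin Moseley, Kirk Pruhs, and Clifford Stein.
\newblock An $\mathcal{O}(\log\log m)$-competitive algorithm for online machine minimization.
\newblock In {\em Proc. IEEE Real-Time Systems Symposium (RTSS'17)}, 2017.

\bibitem{Lin}
Minghong Lin, Adam Wierman, Lachlan~L.~H. Andrew, and Eno Thereska.
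\newblock Dynamic right-sizing for power-proportional data centers.
\newblock {\em IEEE/ACM Transactions on Networking}, 21(5):1378--1391, 2013.

\bibitem{Energy}
{\em Minimum-energy scheduling with wake-up costs: Online equivalence and offline complexity}.
\newblock Preprint, arXiv:2612.08972, 2026.

\bibitem{Phillips}
Cynthia~A. Phillips, Cliff Stein, Eric Torng, and Joel Wein.
\newblock Optimal time-critical scheduling via resource augmentation.
\newblock {\em Algorithmica}, 32(2):163--200, 2002.
\newblock Preliminary version in STOC'97.

\bibitem{Topkis}
Donald~M. Topkis.
\newblock Minimizing a submodular function on a lattice.
\newblock {\em Operations Research}, 26(2):305--321, 1978.

\end{thebibliography}

\end{document}
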